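\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\renewcommand{\P}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}

\begin{document}

\title{Superdiffusivity and law of large numbers for\\
random walks driven by asymmetric exclusion}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider a random walk on $\Z$ that drifts to the right on the particles of an asymmetric exclusion process in equilibrium, and to the left on its holes. We prove that if the particles drift to the left, at any non-zero speed smaller than the local drift of the walk, then there is a density at which the walk is superdiffusive: at all large times $t$ its fluctuations are at least of order $t^{2/3}$. No parameter has to be small. We also prove that the walk, and its analogues on $\Z^d$, have a deterministic global speed for every finite-range exclusion process, in every dimension and at every density. The latter follows from a general criterion that requires neither ellipticity nor mixing in time.
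\end{abstract}

\section{Introduction and main results}\label{S1}

Section~\ref{S1} describes the model, introduces a property of the environment called lateral mixing, and states our two theorems. Section~\ref{S2} derives the law of large numbers from lateral mixing by means of a planar representation of the walk. Section~\ref{S3} proves superdiffusivity with the help of a finite-size criterion on the scale $t^{2/3}$. Appendix~\ref{appA} shows that exclusion processes are laterally mixing, and Appendix~\ref{appB} treats the walk at low density.

\subsection{Model}

The environment is a c\`adl\`ag process $\xi=(\xi_t)_{t\in\R}$ on $\{0,1\}^{\Z^d}$ whose law is invariant under shifts of space and time. Our main example is the \emph{exclusion process}. Fix a finitely supported $p\colon\Z^d\setminus\{0\}\to[0,\infty)$, and let a particle at $x$ jump to $x+z$ at rate $p(z)$ when that site is vacant. The Bernoulli product measure $\nu_\rho$, $\rho\in(0,1)$, is an equilibrium \cite{Li}, and we take $\xi$ stationary with this marginal. Its \emph{characteristic velocity} is
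\begin{equation}
c(\rho)=(1-2\rho)\sum_z z\,p(z).
\end{equation}

Let $a_0,a_1\colon\Z^d\to[0,\infty)$ be finitely supported and let $R$ be a cylinder function with values in $[0,1]$. Given $\xi$, the walk $X=(X_t)_{t\ge0}$ starts at $0$ and jumps
\begin{equation}\label{rates}
x\to x+z\quad\text{at rate}\quad R\big(\xi_t(x+\cdot)\big)\,a_1(z)+\big[1-R\big(\xi_t(x+\cdot)\big)\big]\,a_0(z).
\end{equation}
We write $\P$ for the joint (annealed) law, and $\P^\rho$ when $\xi$ is an exclusion process of density $\rho$. The walk of Avena, den Hollander and Redig \cite{AHR} is the case
\begin{equation}\label{ahr}
d=1,\quad R(\eta)=\eta(0),\quad a_1(1)=a_0(-1)=\alpha,\quad a_1(-1)=a_0(1)=\beta,
\end{equation}
with $0<\beta<\alpha$ and no other jumps.

\subsection{Lateral mixing and law of large numbers}

For $e\in\{\pm e_1,\dots,\pm e_d\}$, $u\in\R$ and $K,g\ge1$, consider the tilted cone
\begin{equation}
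\cC=\big\{(x,t)\colon t\ge0,\ x\cdot e\ge ut+g,\ \|x\|\le K(t+g)\big\}
\end{equation}
and its mirror image $-\cC$, which lies in the past.

\begin{definition}\label{latmix}
The environment is laterally mixing with velocity $c\in\R^d$ if, for all $e$, $K$ and $u>c\cdot e$, the supremum of $|\P(A\cap B)-\P(A)\P(B)|$ over events $A$ and $B$ determined by $\xi$ in $-\cC$ and $\cC$, respectively, decays faster than any power of $g$.
\end{definition}

This says that information does not travel at a velocity other than $c$. Along $c$ it may persist forever.

\begin{theorem}\label{LLN}
If $\xi$ is laterally mixing, then there is a deterministic $v\in\R^d$ such that
\begin{equation}
\lim_{t\to\infty}X_t/t=v\qquad\P\text{-a.s.}
\end{equation}
Every finite-range exclusion process is laterally mixing with velocity $c(\rho)$, for all $d\ge1$ and $\rho\in(0,1)$.
\end{theorem}

\subsection{Superdiffusivity}

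Take the walk \eqref{ahr} on the nearest-neighbor exclusion process with rates $p_\pm=p(\pm1)\ge0$, and write $v(\rho)$ for its speed. Put $\kappa=p_--p_+$, so that $c(\rho)=\kappa(2\rho-1)$. Our main result is the following.

\begin{theorem}\label{SUPER}
Suppose that $0<\kappa<\alpha-\beta$. Then
\begin{equation}\label{rhostar}
\rho_*=\sup\{\rho\in(0,1)\colon v(\rho)<c(\rho)\}
\end{equation}
lies in $(0,1)$, and there is a $\delta>0$ such that
\begin{equation}\label{super}
\liminf_{T\to\infty}\P^{\rho_*}\Big(\sup_{t\le T}|X_t-v(\rho_*)t|>\delta\,T^{2/3}\Big)\ge\delta.
\end{equation}
\end{theorem}

In particular, at density $\rho_*$ the walk has no functional limit on the scale $\sqrt T$, or on any scale $o(T^{2/3})$, not even along a subsequence. For a given walk and a given $p_+$, every sufficiently small $\kappa>0$ has this effect.

The mechanism is simple. Both $v$ and $c$ increase with the density, and at $\rho_*$ the former overtakes the latter. Raising the density by $T^{-1/3}$ moves the characteristics by an amount of order $T^{2/3}$ in time $T$, and so must move the walk by at least as much. But in time $T$ the walk depends on a window of length of order $T^{2/3}$, in which density changes of order $T^{-1/3}$ occur spontaneously.

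\subsection{Discussion and outline}

The law of large numbers (LLN) in \cite{AHR} assumes cone-mixing, a uniform condition that excludes exclusion processes. For symmetric exclusion on $\Z$, Hil\'ario, Kious and Teixeira \cite{HKT} proved the LLN at all but two densities, with Gaussian fluctuations when the speed is non-zero. Conchon-Kerjan, Kious and Rodriguez \cite{CKR} reduced the exceptions to one. For asymmetric exclusion on $\Z$, Arcanjo, Baldasso, Hil\'ario and dos Santos \cite{ABHS} obtained the LLN under an a priori ballisticity assumption. Conchon-Kerjan and Palaniappan \cite{CP} treated independent particles with drift, outside exceptional densities, and left asymmetric exclusion open. For independent particles in high dimensions see \cite{BV}. Theorem~\ref{LLN} needs no ballisticity and has no exceptional densities.

Whether a walk in a conservative environment can fluctuate anomalously was studied numerically in \cite{AT} and is raised as an open problem in \cite{HKT}. For a passive particle sliding on a growing interface, the exponent $2/3$ is predicted in \cite{BP,DK}. It is the exponent of the second class particle \cite{BS09,BS10}, which however shares its clocks with the environment. We know of no published superdiffusive lower bound for the walk \eqref{ahr} on an exclusion process.

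Several of our tools are borrowed. The two-stream representation in Section~\ref{S2.1} is due to Holmes and Salisbury \cite{HS}, who used it for static i.i.d.\ environments. Lateral decoupling appears in \cite{HKT,ABHS}, renormalization with sprinkling in \cite{HHSST}, and the use of ordered paths in \cite{BHT}. Our bound on passage times is in the spirit of Zerner \cite{Ze}. The label arguments in Section~\ref{S3.1} are those of Bal\'azs and Sepp\"al\"ainen \cite{BS09}, and the wedge comparison in Section~\ref{S3.3} is a particle version of the crossing lemma of last-passage percolation \cite{CaPi}. Appendix~\ref{appA} combines the method of Davies \cite{Da} with the expansion of the generator used in \cite{LQSY}. The only fluctuation estimate taken from the literature is \eqref{BS}.

Some questions remain open here. We prove no matching upper bound in \eqref{super}, and we do not locate $\rho_*$ beyond \eqref{rhostar}. Theorem~\ref{SUPER} does not cover $\kappa\le0$ or $\kappa\ge\alpha-\beta$. In particular, it does not determine the fluctuations on symmetric exclusion. Theorem~\ref{LLN} relies on the rates in \eqref{rates} lying on a line segment.

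Below, $C$ and $\gamma$ are positive constants that may change from line to line.

\section{Proof of Theorem~\ref{LLN}}\label{S2}

We prove the first assertion here and the second in Appendix~\ref{appA}. Section~\ref{S2.1} turns $X$ into a directed path in the plane, and Section~\ref{S2.2} transfers the mixing property to the plane. Section~\ref{S2.3} bounds passage times from below by sums of almost independent variables. Section~\ref{S2.4} shows that these bounds are asymptotically sharp, and Section~\ref{S2.5} concludes.

\subsection{Planar embedding}\label{S2.1}

By adding jumps of size zero, we may assume that $a_0$ and $a_1$ have the same total mass $U>0$. Put $m_k=\sum_z z\,a_k(z)$ and $m(\theta)=(1-\theta)m_0+\theta m_1$. Let $S^0,S^1,\sigma$ be two-sided random walks vanishing at index $0$. The steps of $S^k$ have law $a_k/U$, and those of $\sigma$ are exponential with rate $U$. Let $(V_z)_{z\in\Z^2}$ be i.i.d.\ uniform on $[0,1]$. These \emph{auxiliary variables} are independent of each other and of $\xi$. For $z=(i,j)\in\Z^2$ define
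\begin{equation}
\begin{gathered}
n(z)=i+j,\qquad x(z)=S^0_i+S^1_j,\qquad t(z)=\sigma_{n(z)+1},\\
\omega(z)=1\big\{V_z<R\big(\xi_{t(z)}(x(z)+\cdot)\big)\big\}.
\end{gathered}
\end{equation}
The field $\omega$ is stationary on $\Z^2$, as is seen by conditioning on the auxiliary variables.

The \emph{free path} starts at $0$, steps by $(0,1)$ where $\omega=1$, and steps by $(1,0)$ where $\omega=0$. Write $(n-J_n,J_n)$ for its position after $n$ steps. Every step uses a new $V_z$ and a new increment of $S^0$ or $S^1$. Hence the process that equals $x(n-J_n,J_n)$ on $[\sigma_n,\sigma_{n+1})$ is a version of $X$. By the strong law for $S^0,S^1,\sigma$,
\begin{equation}
X_{\sigma_n}/\sigma_n-m(J_n/n)\to0\qquad\text{a.s.}
\end{equation}
If $m_0=m_1$, we are done. Otherwise choose $e$ with $(m_1-m_0)\cdot e>0$, and define $\theta_c\in\R$ by $m(\theta_c)\cdot e=c\cdot e$. We must show that $J_n/n$ has a deterministic limit.

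\begin{proposition}\label{dich}
Let $\theta\in(0,1)$ and $\theta>\theta_c$. Then either $\limsup_n J_n/n\le\theta$ a.s., or $J_n/n$ converges a.s.\ to a constant.
\end{proposition}

Fix such a $\theta$, and call $h(z)=j-\theta n(z)$ the \emph{height} of $z=(i,j)$.

\subsection{Mixing in the plane}\label{S2.2}

For $g\in\mathbb N$, let
\[
D^-=\{z\ne0\colon i\le0,\ j\le0,\ h(z)\le0\},\qquad D^+_g=\{z\colon i\ge0,\ j\ge g,\ h(z)\ge0\}.
\]
Let $\Phi(g)$ be the supremum of $|\P(A\cap B)-\P(A)\P(B)|$ over events $A$ and $B$ determined by $\omega$ in $D^-$ and $D_g^+$, respectively.

\begin{lemma}\label{phi}
$\Phi(g)$ decays faster than any power of $g$.
\end{lemma}

\begin{proof}
Choose $u$ with $c\cdot e<u<m(\theta)\cdot e$, and put $\Delta=(m(\theta)\cdot e-u)/U>0$. Then
\[
(im_0+jm_1)\cdot e-u\,n(z)=U\Delta\,n(z)+h(z)\,(m_1-m_0)\cdot e.
\]
For each $\varepsilon>0$, outside an event of probability at most $Ce^{-\gamma g}$,
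\[
\|x(z)-(im_0+jm_1)/U\|+|t(z)-n(z)/U|\le\varepsilon(|n(z)|+g)\quad\text{on }D^-\cup D^+_g.
\]
For small $\varepsilon$ this gives $x(z)\cdot e-ut(z)\ge\frac45\Delta g$ on $D_g^+$ and $x(z)\cdot e-ut(z)\le\frac15\Delta g$ on $D^-$. It also gives $\|x(z)\|\le C(|t(z)|+g)$. Moreover $t(z)>0$ on $D^+_g$ and $t(z)\le0$ on $D^-$.

Thus, for large $g$ and given the auxiliary variables, $A$ and $B$ depend on $\xi$ in a translate of the pair of cones in Definition~\ref{latmix}, with gap $\Delta g/4$. Their conditional covariance therefore decays faster than any power. Their conditional probabilities are functions of disjoint sets of auxiliary variables, and so are independent.
\end{proof}

\subsection{Reflected paths}\label{S2.3}

The \emph{reflected path} $Y^z$ starts at $z$ and follows $\omega$, except that it steps by $(0,1)$ whenever its height is less than $h(z)$. Let $\tau^z(r)\in[r,\infty]$ be the number of steps it needs to reach height at least $h(z)+r$. Write $Y=Y^0$ and $\tau=\tau^0$.

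Two paths can only change their order by meeting. Hence $Y$ stays weakly above the free path. Similarly, if $h(z)\ge0$ and $z$ is weakly above $Y$ on the diagonal $n(z)$, then $Y^z$ stays weakly above $Y$. Suppose that $\tau(r)<\infty$ and put $z'=Y_{\tau(r)}+(0,g)$. Then $z'$ is weakly above $Y$ and $h(z')<r+g+1$, so
\begin{equation}\label{restart}
\tau(r+g+1+r')\ge\tau(r)+g+\tau^{z'}(r'),\qquad r'>0.
\end{equation}

Let $w_k=2^{8^k}$. For a large $k$, abbreviate
\[
w=w_k,\quad g=\sqrt w,\quad w'=w+g+1,\quad W=w_{k+3},\quad I=\lfloor W/w'\rfloor,
\]
and define
\begin{equation}
\mu_k=w^{-1}\,\E[\tau(w)\wedge w^2]\in[1,w].
\end{equation}
For $0\le l<I$ with $\tau(lw')\le W^2$, put $z_l=Y_{\tau(lw')}$, $z_l'=z_l+(0,g)$ and $T_l=\tau^{z_l'}(w)\wedge w^2$. By \eqref{restart},
\begin{equation}\label{incr}
\tau((l+1)w')-\tau(lw')\ge T_l.
\end{equation}
If $\tau(lw')>W^2$, let $T_l$ be an independent copy of $\tau(w)\wedge w^2$. Let $G_k$ be the event that
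\begin{equation}
\Big|\sum_{l\le s<l'}T_s-(l'-l)\,w\mu_k\Big|\le l'-l\qquad\text{for all }0\le l<l'\le I\text{ with }l'-l\ge w^6.
\end{equation}

\begin{lemma}\label{good}
$\P(G_k^c)$ decays faster than any power of $w_k$.
\end{lemma}

\begin{proof}
On $\{z_l=z\}$, the path $Y^{z_l'}$ reads $\omega$ only in $z+D_g^+$. Before it arrives at $z$, the path $Y$ reads $\omega$ only in $z+D^-$.

The same is true of $Y^{z_s'}$, $s<l$, before time $\tau^{z_s'}(w)$. Indeed, the points that it visits have height less than $h(z)$ and, by \eqref{restart}, lie on diagonals before $n(z)$. So their second coordinate is at most that of $z$. Their first coordinate is at most that of $z$ because they lie weakly above $Y$.

There are at most $(W^2+1)^2$ possible $z$ and $w^2$ possible values of $T_l$. By induction on $l$, the law of $(T_l)_{l<I}$ is therefore within total variation distance $CIw^2W^4\Phi(g)$ of that of i.i.d.\ copies of $\tau(w)\wedge w^2$. For these, Hoeffding's inequality bounds the probability of $G_k^c$ by $2I^2e^{-2w^2}$.
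\end{proof}

\subsection{LLN for the passage times}\label{S2.4}

\begin{lemma}\label{passage}
There is a $\mu\in[1,\infty]$ such that $\tau(r)/r\to\mu$ a.s.
\end{lemma}

\begin{proof}
By \eqref{incr}, on $G_k$ we have
\begin{equation}\label{lower}
\tau(r)\ge W^2\wedge\sum_{l<\lfloor r/w'\rfloor}T_l\ge(1-Cw^{-1/2})\,\mu_k\,r,\qquad w_{k+1}\le r\le W.
\end{equation}
Taking $r=w_{k+1}$, we get $\mu_{k+1}\ge(1-Cw_k^{-1/2})\mu_k$. Hence $\mu_k$ converges to some $\mu\in[1,\infty]$. By \eqref{lower} and Borel--Cantelli, $\liminf_r\tau(r)/r\ge\mu$ a.s.

Suppose that $\mu<\infty$. Fix $\varepsilon\in(0,1)$ and put
\[
\pi_k=\P\big(\tau(r)\ge(\mu+2\varepsilon)r\text{ for some }r\in[w_{k+1},w_{k+2}]\big).
\]
Call $l\le I/2$ \emph{slow} if $\tau(lw')\le W^2$ and the event in this display occurs for $\tau^{z_l'}$. We have $\P(\tau(W)\ge W^2)\le\mu_{k+3}/W\le\frac12$ for large $k$. Summing over $z_l$ as in Lemma~\ref{good}, we obtain
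\begin{equation}\label{slowprob}
\P(l\text{ is slow})\ge\tfrac12\pi_k-CW^4\Phi(g).
\end{equation}

Work on $G_k\cap\{\tau(W)\le W^2\}$. Let $l$ be slow with witness $r$, and put $l'=l+\lceil(r+g+1)/w'\rceil$. Then $l'\le I$, $l'-l\ge w^6$ and $r\ge(l'-l)w$. For large $k$ we have $\mu_k+1/w\le\mu+\varepsilon$, so \eqref{restart} gives
\[
\tau(l'w')-\tau(lw')\ge(\mu+2\varepsilon)(l'-l)w\ge\sum_{l\le s<l'}T_s+\varepsilon w(l'-l).
\]
Proceeding from the left, cover all slow indices by disjoint intervals $[l,l')$ of this kind, and use \eqref{incr} elsewhere. This yields
\begin{equation}
\tau(W)\wedge W^2\ge\sum_{l<I}T_l+\varepsilon w\,\#\{\text{slow indices}\}.
\end{equation}
The right-hand side never exceeds $W^2$, so the inequality holds on all of $G_k$. Taking expectations and using \eqref{slowprob}, we find
\[
\mu_{k+3}\ge\mu_k+\tfrac15\varepsilon\pi_k-Cw_k^{-1/2}.
\]
Since $(\mu_k)$ is bounded, $\sum_k\pi_k<\infty$. Hence $\limsup_r\tau(r)/r\le\mu+2\varepsilon$ a.s.
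\end{proof}

\subsection{LLN for the walk}\label{S2.5}

\begin{proof}[Proof of Proposition~\ref{dich}]
If $\mu=\infty$, then $\limsup_n h(Y_n)/n\le0$, and so $\limsup_n J_n/n\le\theta$.

If $\mu<\infty$, then $\tau(r+1)-\tau(r)=o(r)$, and hence $h(Y_n)/n\to1/\mu$. This gives $\limsup_n J_n/n\le\theta+1/\mu$. It also shows that $Y$ is reflected only finitely often.

Now let $z=(K,-K)$. By stationarity, with probability tending to one as $K\to\infty$, the path $Y^z$ is not reflected after its first $K$ steps. After these steps its second coordinate is at most $0\le J_K$, so it then stays weakly below the free path. Therefore $\liminf_n J_n/n\ge\theta+1/\mu$ a.s.
\end{proof}

Interchanging $a_0$ and $a_1$ and replacing $e$ by $-e$, we get the corresponding alternative for $\theta<\theta_c$, with $\liminf_n J_n/n\ge\theta$. If the second option occurs for some $\theta$, then we are done. Otherwise $J_n/n$ converges a.s.\ to the point of $[0,1]$ closest to $\theta_c$. This proves the first assertion of Theorem~\ref{LLN}.

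\section{Proof of Theorem~\ref{SUPER}}\label{S3}

Section~\ref{S3.1} gives a maximal inequality for the second class particle, which Section~\ref{S3.2} turns into decoupling estimates. Section~\ref{S3.3} proves a finite-size criterion for $v(\rho)<c(\rho)$. Section~\ref{S3.4} shows that small fluctuations at one density imply the criterion at a slightly larger one, and Section~\ref{S3.5} concludes.

Throughout, $\kappa>0$, and exclusion processes are coupled by using the same Poisson clocks on the oriented bonds. This coupling preserves order. The model is invariant under the map
\begin{equation}\label{sym}
x\mapsto-x,\qquad\eta\mapsto1-\eta,\qquad\rho\mapsto1-\rho.
\end{equation}
In particular, $v(1-\rho)=-v(\rho)$ and $c(1-\rho)=-c(\rho)$.

\subsection{Second class particles}\label{S3.1}

Start two processes from $\eta$, one with a hole and one with a particle at the origin. They differ at a single site $Q_t$, the \emph{second class particle} in $\eta$. For $\eta$ with law $\nu_\rho$, Bal\'azs and Sepp\"al\"ainen (\cite[Theorem 1.1]{BS09}, see also \cite{BS10}) proved that
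\begin{equation}\label{BS}
\E^\rho|Q_t-c(\rho)t|^2\le C_I\,t^{4/3},\qquad t\ge1,\ \rho\in I,
\end{equation}
for every compact $I\subset(0,1)$.

Given two coupled processes $\underline\xi\le\overline\xi$, label the sites where they differ from left to right. Rings of a clock between two such discrepancies do not affect the pair. So, given the pair, these rings are still Poisson. An extra particle added to $\underline\xi$ at a discrepancy remains on the discrepancies. Its label moves down at rate $p_-$ and up at rate $p_+$, whenever the discrepancy with the new label is adjacent. For a particle removed from $\overline\xi$, the two rates are interchanged.

\begin{lemma}[\cite{BS09}]\label{concave}
If $\eta\le\eta'$, then the second class particles $Q$ in $\eta$ and $Q'$ in $\eta'$ can be coupled so that $Q_t\le Q_t'$ for all $t$.
\end{lemma}

\begin{proof}
Start $\underline\xi$ from $\eta$ with a hole at $0$, and $\overline\xi$ from $\eta'$ with a particle at $0$. Then $Q$ is an added particle and $Q'$ a removed one. Let their labels move independently when they differ. When they agree, let $Q$ move up only together with $Q'$, and $Q'$ move down only together with $Q$. This is possible because $p_+<p_-$.
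\end{proof}

Put $\Psi_\rho(T,y)=\P^\rho\big(\sup_{t\le T}|Q_t-c(\rho)t|\ge y\big)$.

\begin{lemma}\label{max}
For $T\ge1$ and $y>0$,
\begin{align}
\Psi_\rho(T,y)&\le C_I\,T^{4/3}y^{-2},\qquad\rho\in I,\label{max1}\\
\Psi_\rho(T,y)&\le C\,T^{8/5}y^{-2},\qquad\rho\in(0,1),\label{max2}
\end{align}
where $I\subset(0,1)$ is compact and $C$ does not depend on $\rho$.
\end{lemma}

\begin{proof}
Write $c=c(\rho)$. For \eqref{max1}, we may assume that $T=2^J$ and $y\ge2T^{2/3}$. By \eqref{sym} it suffices to treat deviations to the left. Realize $Q$ as an extra particle added to the stationary process $\xi$, on the event $\{\xi_0(0)=0\}$.

Let $Q^{x,s}$ be an extra particle added at time $s$ at the rightmost hole in $(-\infty,x]$. Two extra particles, each added to $\xi$ on its own, cannot cross: when they occupy the two ends of a bond, a ring on that bond makes them coincide. The distance from $x$ to the hole is geometric. Given this distance, the configuration off the hole dominates $\nu_\rho$. By Lemma~\ref{concave} and \eqref{BS},
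\begin{equation}\label{deficit}
\E^\rho\big[(x+ct-Q^{x,s}_{s+t})_+^2\big]\le Ct^{4/3},\qquad t\ge1.
\end{equation}

Put $t_j=2^{J-j}$ and $y_j=2^{-j/10}y\ge2$ for $0\le j\le J$. For an integer $s\le T$ with binary expansion $s=\sum_{j\in S}t_j$, let $x(s)=\lfloor cs-\sum_{j\in S}y_j\rfloor$. For $s\ge1$, let $j=\max S$ and $s'=s-t_j$. By \eqref{deficit}, the event $Q^{x(s'),s'}_s<x(s)$ has probability at most $Ct_j^{4/3}y_j^{-2}$. At most $2^j$ values of $s$ share the same $j$, so these probabilities sum to at most
\[
CT^{4/3}y^{-2}\sum_j2^{j(1-4/3+1/5)}\le CT^{4/3}y^{-2}.
\]
If none of these events occurs, then induction gives $Q_s\ge x(s)\ge cs-Cy$ for all integers $s\le T$. Since $Q$ jumps at a bounded rate, it moves by more than $y$ in one of the unit intervals with probability at most $CTe^{-y}$. Rescaling $y$ gives \eqref{max1}.

For \eqref{max2}, Lemma~\ref{davies} with $\theta=T^{-3/4}$ gives
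\[
\P^\rho(|Q_t-ct|\ge y)\le CT^{3/4}\exp(-yT^{-3/4}),\qquad t\le T+1.
\]
After any stopping time, $Q$ stays put for one unit of time with probability bounded below. Hence $\Psi_\rho(T,y)\le CT^{7/4}\exp(-yT^{-3/4})$. This implies \eqref{max2} for $y\ge T^{4/5}$, and for smaller $y$ there is nothing to prove.
\end{proof}

\subsection{Decoupling}\label{S3.2}

\begin{lemma}\label{front}
Let $T,y\ge1$. The following hold with $C$ depending only on $p_\pm$.

{\rm(a)} Suppose that the law of $\eta$ dominates $\nu_\rho$, and that $\eta'\ge\eta$ agrees with $\eta$ on $(-\infty,0)$. Then, outside an event of probability $C\Psi_\rho(T,y)$, the processes started from $\eta$ and $\eta'$ agree on $\{x\le c(\rho)t-y,\ t\le T\}$.

{\rm(b)} Suppose that the law of $\eta$ is dominated by $\nu_\rho$, and that $\eta'\le\eta$ agrees with $\eta$ on $(0,\infty)$. Then the same holds on $\{x\ge c(\rho)t+y,\ t\le T\}$.

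{\rm(c)} Under $\P^\rho$, two events determined by $\xi$ during $[0,T]$ on $\{x\le c(\rho)t-4y\}$ and $\{x\ge c(\rho)t+4y\}$, respectively, have covariance at most $C\Psi_\rho(T,y)$ in absolute value.
\end{lemma}

\begin{proof}
(a) Start $\underline\xi$ from $\eta$ with a hole at $0$, and $\overline\xi$ from $\eta$ with particles on all of $[0,\infty)$. The two processes of interest lie between these. Give the leftmost discrepancy the label $0$, and let $\sigma$ be the first time that it enters $\{x\le c(\rho)t-y\}$.

Given $(\underline\xi,\overline\xi)$, the label of $Q$ is a birth-and-death chain started at $0$, whose edges open and close in time. The geometric law with ratio $p_+/p_-$ is invariant for it. By monotonicity, the label is $0$ at any given time with conditional probability at least $\kappa/p_-$. Since $\sigma$ is determined by the pair, Lemma~\ref{concave} gives
\[
\frac{\kappa}{p_-}\,\P(\sigma\le T)\le\P\big(Q_t\le c(\rho)t-y\text{ for some }t\le T\big)\le\Psi_\rho(T,y).
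\]

(b) This follows from (a) and \eqref{sym}.

(c) Repeat the argument for (a), but keep $\overline\xi$ equal to $1$ on $\{x\ge c(\rho)t+y\}$. Then $\overline\xi$ is a function of $\eta$ on $(-\infty,0)$ and of the clocks on bonds that meet $\{x<c(\rho)t+y\}$. New discrepancies are now created, but only in $\{x\ge c(\rho)t+y\}$.

Define the birth-and-death chain as before, ignoring these creations. It equals the label of $Q$ until $Q$ enters that region. So, if $\sigma\le T$ and the chain is at $0$ at time $\sigma$, then $|Q_t-c(\rho)t|\ge y$ for some $t\le T$. Thus again $\P(\sigma\le T)\le C\Psi_\rho(T,y)$.

Apply this with the origin moved to $-\lceil2y\rceil$, and apply its mirror image at $\lceil2y\rceil$. Outside an event of probability $C\Psi_\rho(T,y)$, in the two regions $\xi$ agrees with two processes built from disjoint initial data and disjoint clocks.
\end{proof}

\subsection{A finite-size criterion}\label{S3.3}

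Give each site an independent Poisson process of rate $\alpha+\beta$ with uniform marks. At a point $(x,t)$ of this process, put the \emph{arrow} $+1$ if the mark is at most $[\beta+(\alpha-\beta)\xi_t(x)]/(\alpha+\beta)$, and $-1$ otherwise. Elsewhere the arrow is $0$. The walk follows the arrows.

A \emph{barrier} is a c\`adl\`ag path $\Gamma$ in $\Z$, with finitely many jumps, such that $\Gamma_t-\Gamma_{t-}$ is always at least the arrow at $(\Gamma_{t-},t)$. We use four immediate properties:
\begin{itemize}
\item The walk is a barrier.
\item A walk that starts weakly to the left of a barrier stays there.
\item A barrier remains a barrier when particles are removed from $\xi$.
\item Two barriers can be concatenated if the second starts weakly to the right of the end of the first.
\end{itemize}
The first three show that $v$ is non-decreasing in $\rho$.

Let $0<\rho<\rho+\epsilon<1$, and write $c=c(\rho)$ and $b=\kappa\epsilon$. Let $\cB(T,u)$ be the event that there is a barrier on $[0,T]$ with
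\begin{equation}\label{box}
\Gamma_0\ge0,\qquad\Gamma_T\le(c-u)T,\qquad|\Gamma_t-ct|\le4bT\quad\text{for all }t\le T.
\end{equation}
This event is decreasing in $\xi$ and is determined inside the box $\{|x-ct|\le4bT,\ 0\le t\le T\}$.

\begin{proposition}\label{crit}
There is a $\delta_0>0$, depending only on $p_\pm$, with the following property. Let $T\ge1$ and $u\in[b,3b]$. Suppose that, for some $H$ with $1\le H\le\delta_0(bT)^2$,
\begin{equation}\label{hypH}
\Psi_{\rho'}(t,y)\le H\,(t/T)^{8/5}y^{-2}\qquad\text{for all }t\ge T,\ y>0,\ \rho'\in[\rho,\rho+\epsilon],
\end{equation}
and that $\P^{\rho+\epsilon}(\cB(T,u)^c)\le\delta_0$. Then $v(\rho)\le c(\rho)-u+\frac12b$.
\end{proposition}

\begin{proof}
Note that $bT\ge\delta_0^{-1/2}$ is large. Put $T_0=T$, $u_0=u$ and
\[
N_k=2^{k+7},\quad T_{k+1}=N_kT_k,\quad u_{k+1}=u_k-31b/N_k,\quad\rho_k=\rho+2^{-k}\epsilon.
\]
Then $u-\frac12b\le u_k\le3b$. Let $q_k=\P^{\rho_k}(\cB(T_k,u_k)^c)$. We show by induction that $q_k\le1/(8N_k^2)$. By monotonicity this gives
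\[
\P^\rho\big(X_{T_k}\le(c-u+\tfrac12b)T_k\big)\ge\tfrac12\qquad\text{for all }k,
\]
and the claim follows from Theorem~\ref{LLN}.

Put $D=\lfloor(c-u_k)T_k\rfloor$ and $L=\lceil30bT_k\rceil$. For $j\in\{0,1\}$ and $0\le i<N_k$, call block $i$ of lane $j$ \emph{bad} if the translate of $\cB(T_k,u_k)$ by $(jL+iD,iT_k)$ fails. If one lane has no bad block, then its barriers can be concatenated. The result starts in $[0,\infty)$, ends to the left of $L+N_kD\le(c-u_{k+1})T_{k+1}$, and satisfies
\[
|\Gamma_t-ct|\le L+N_k(3bT_k+1)+4bT_k\le4bT_{k+1}.
\]
Thus, if $\cB(T_{k+1},u_{k+1})$ fails, then there is a bad block $i$ in lane $0$ and a bad block $i'$ in lane $1$. We estimate the probability of such a pair under $\P^{\rho_{k+1}}$. The two boxes are disjoint, so they use independent marked Poisson points.

\emph{Case $|i-i'|\le1$.} Both boxes lie in a time interval of length $2T_k$. Measured along the direction $c$, the gap between them is at least $18bT_k$, and $0\le c(\rho_{k+1})-c\le b$. So they lie on opposite sides of a line of velocity $c(\rho_{k+1})$, at distance at least $4bT_k$ from it. By Lemma~\ref{front}(c), the probability is at most $q_k^2+C\Psi_{\rho_{k+1}}(2T_k,bT_k)$.

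\emph{Case $|i-i'|\ge2$.} Shift time so that the later box occupies $[T_k,2T_k]$. The earlier box then lies in $t\le0$. Let $\xi'$ start at time $0$ from an independent sample of $\nu_{\rho_k}$, and let it use the same clocks as $\xi$.

For $a\in\Z$, let $\zeta$ start from $\xi_0$ with all particles in $(-\infty,a)$ removed. Let $\zeta'$ start from $\xi_0'$ with all sites in $[a,\infty)$ filled. Then $\zeta\le\zeta'$ initially, and hence at all times. Take $y=2^{-k-2}bT_k$. By Lemma~\ref{front}(b) and (a), we have $\xi=\zeta\le\zeta'=\xi'$ on the wedge
\[
c(\rho_{k+1})t+y\le x-a\le c(\rho_k)t-y,\qquad t\le2T_k,
\]
outside an event of probability $C\max_{\rho'}\Psi_{\rho'}(2T_k,y)$, where $\rho'\in\{\rho_k,\rho_{k+1}\}$. Since $c(\rho_k)-c(\rho_{k+1})=2^{-k}b$, the wedge has width at least $2y$ from time $T_k$ on. So $C2^k$ such wedges cover the later box. Badness is increasing in the environment, and $\xi'$ is independent of the past. The probability is therefore at most $q_k^2+C2^k\max_{\rho'}\Psi_{\rho'}(2T_k,y)$.

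Combining the two cases with \eqref{hypH}, we get
\begin{equation}
q_{k+1}\le N_k^2\big[q_k^2+C\delta_0\,8^k\,(T_k/T)^{-2/5}\big].
\end{equation}
Since $T_k/T\ge2^{k(k-1)/2}$, the sequence $N_k^4\,8^k(T_k/T)^{-2/5}$ is bounded. For small $\delta_0$, the bound $q_k\le1/(8N_k^2)$ therefore holds at $k=0$ and implies $q_{k+1}\le1/(32N_k^2)=1/(8N_{k+1}^2)$.
\end{proof}

A long barrier can also be assembled from short ones. Let $T=nw$ with $n\in\mathbb N$, and let $F$ be the event that there is a barrier on $[0,w]$ with
\begin{equation}\label{short}
\Gamma_0\ge0,\qquad\Gamma_w\le(c-3b)w-1,\qquad\sup_{t\le w}|\Gamma_t|\le Kw.
\end{equation}
Concatenating the translates of $F$ by $(\lfloor(c-3b)iw\rfloor,iw)$, $0\le i<n$, we see that, at any density,
\begin{equation}\label{chain}
\P(\cB(T,3b)^c)\le n\,\P(F^c)\qquad\text{provided that }(K+\kappa)w+1\le bT.
\end{equation}

\subsection{Small fluctuations imply the criterion}\label{S3.4}

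\begin{proposition}\label{local}
Let $\rho_0\in(0,1)$, and suppose that $v_0=v(\rho_0)$ and $c_0=c(\rho_0)$ satisfy $v_0\le c_0$. There is a $\delta>0$ with the following property. If
\begin{equation}\label{tube}
\P^{\rho_0}\Big(\sup_{t\le T}|X_t-v_0t|\le\delta T^{2/3}\Big)\ge1-\delta
\end{equation}
for arbitrarily large $T$, then $v(\rho)<c(\rho)$ for some $\rho>\rho_0$. If $v_0<c_0$, then even $v(\rho)<c_0$.
\end{proposition}

\begin{proof}
We choose first a large $A$, then a small $\delta$, and then a large $T$ satisfying \eqref{tube}. Put $\epsilon=AT^{-1/3}$ and $\rho=\rho_0+\epsilon$, so that $c=c_0+2b$ and $bT=\kappa AT^{2/3}$. By \eqref{max1}, condition \eqref{hypH} holds with $H=CT^{4/3}$, and $H\le\delta_0(bT)^2$ for large $A$. Let $u=b$ if $v_0=c_0$, and $u=3b$ if $v_0<c_0$. Write $\cB=\cB(T,u)$. By Proposition~\ref{crit}, it suffices to show that $\P^{\rho_0+2\epsilon}(\cB^c)\le\delta_0$.

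\emph{Step 1: $\P^{\rho_0}(\cB^c)\le3\delta$.} If $v_0=c_0$, then on the event in \eqref{tube} the walk itself satisfies \eqref{box}.

Suppose that $v_0<c_0$. Put $s=(c_0-v_0)/10$, $n=\lceil T^{1/3}\rceil$ and $w=T/n$. Let $F'$ be the event that there is a barrier on $[0,w]$ with $\Gamma_0\ge0$ and $|\Gamma_t-v_0t|\le sw$ for all $t\le w$. For small $\delta$, the event in \eqref{tube} implies all the translates $F_i'$ of $F'$ by $(\lfloor v_0iw-\delta T^{2/3}\rfloor,iw)$, $0\le i<n$.

The event $F_i'$ is determined in the region $|x-v_0t|\le2sw$, $iw\le t\le(i+1)w$. Move the origin to the lattice point closest to the line $x=v_0t$ at time $(i-\frac12)w$. Then this region lies in the cone $\cC$ with direction $e=-1$, velocity $-(v_0+5s)>c_0\cdot e$ and gap $sw/3$. The regions of $F_0',\dots,F_{i-2}'$ lie in $-\cC$. Using even $i$ only, lateral mixing gives
\[
1-\delta\le\P^{\rho_0}(F')^{n/2}+o(1),\qquad T\to\infty.
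\]
Hence $n[1-\P^{\rho_0}(F')]\le3\delta$. For large $T$, the event $F'$ implies \eqref{short} with $K=|v_0|+s$. For large $A$, \eqref{chain} applies, and Step 1 follows.

\emph{Step 2: change of density.} Let $a=\lceil8bT\rceil$. Couple three initial configurations $\eta\le\eta'\le\eta''$ with independent sites. Their densities are $\rho_0+2\epsilon$ on $(-a,a)$, on $(-a,\infty)$ and on $\Z$, respectively, and $\rho_0$ elsewhere. Choose the coupling so that any two of them agree wherever their densities agree.

Apply Lemma~\ref{front}(a) at site $a$ to $\eta\le\eta'$, with density $\rho_0$ and $y=bT$. Apply Lemma~\ref{front}(b) at site $-a$ to $\eta'\le\eta''$, with density $\rho_0+2\epsilon$ and $y=bT$. The two characteristic velocities involved are $c\mp2b$. So the processes started from $\eta$ and $\eta''$ agree on the box of $\cB$, outside an event of probability $CT^{4/3}(bT)^{-2}=CA^{-2}$.

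The density of the law of $\eta$ with respect to $\nu_{\rho_0}$ has second moment at most $\exp(C\epsilon^2a)\le\exp(CA^3)$. By Cauchy--Schwarz and Step 1,
\[
\P^{\rho_0+2\epsilon}(\cB^c)\le CA^{-2}+e^{CA^3}\sqrt{3\delta}.
\]
This is at most $\delta_0$ when $A$ is large and then $\delta$ is small.
\end{proof}

\subsection{Conclusion}\label{S3.5}

The assumption $\kappa<\alpha-\beta$ enters only through the next lemma, which is proved in Appendix~\ref{appB}.

\begin{lemma}\label{low}
If $0<\kappa<\alpha-\beta$, then $v(\rho)<c(\rho)$ for all sufficiently small $\rho>0$.
\end{lemma}

By Lemma~\ref{low} and \eqref{sym}, we have $v<c$ near $0$ and $v>c$ near $1$. Hence $\rho_*\in(0,1)$. Suppose that \eqref{super} fails for every $\delta>0$. Then, for every $\delta>0$, \eqref{tube} holds at $\rho_0=\rho_*$ for arbitrarily large $T$.

If $v(\rho_*)\le c(\rho_*)$, then Proposition~\ref{local} gives a $\rho>\rho_*$ with $v(\rho)<c(\rho)$. This contradicts \eqref{rhostar}.

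If $v(\rho_*)>c(\rho_*)$, apply Proposition~\ref{local} at $1-\rho_*$ and use \eqref{sym}. This gives a $\rho<\rho_*$ with $v(\rho)>c(\rho_*)$. Since $v$ and $c$ are non-decreasing, $v>c$ on $[\rho,\rho_*]$. This also contradicts \eqref{rhostar}, and Theorem~\ref{SUPER} is proved.

\appendix

\section{Examples of lateral mixing}\label{appA}

\subsection{Independent sites}

Suppose that the processes $t\mapsto\xi_t(x)$, $x\in\Z^d$, are i.i.d.\ and stationary. For $u>0$, the cones $\cC$ and $-\cC$ use disjoint sets of sites. So $\xi$ is laterally mixing with velocity $0$, whatever its dependence in time.

\subsection{The second class particle in any dimension}

Let $\xi$ be any finite-range exclusion process of density $\rho$. Define $Q$ as in Section~\ref{S3.1}, and let $Q^x$ be the second class particle started at $x$.

\begin{lemma}\label{davies}
There is a $C$, depending only on $p$, such that for all $\rho\in(0,1)$, $e\in\{\pm e_1,\dots,\pm e_d\}$, $\theta\in(0,1]$, $t\ge0$ and $y\in\Z^d$,
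\begin{equation}\label{daviesbd}
\P^\rho(Q_t=y)\le\exp\big(-\theta\,(y-c(\rho)t)\cdot e+C\theta^{4/3}t\big).
\end{equation}
\end{lemma}

\begin{proof}
Write $x_1=x\cdot e$. We may assume that $p(z)z_1\ne0$ for some $z$, since otherwise $Q_t\cdot e=0$ and the bound is trivial. Let $p_s$ and $p_a$ be the even and odd parts of $p$, and put $\chi=\rho(1-\rho)$.

\emph{The generator.} The functions $\varphi_A=\prod_{x\in A}(\eta(x)-\rho)/\sqrt\chi$, with $A$ finite, form an orthonormal basis of $L^2(\nu_\rho)$. A \emph{move} of $A$ is a pair $(y,z)$ with $y\in A$, $y+z\notin A$ and $p_s(z)>0$. It leads to $A^{y,z}=(A\setminus\{y\})\cup\{y+z\}$. The generator $L$ satisfies
\[
L\varphi_A=\chi^{-1/2}\sum_{y\in A,\,x\notin A}\varphi_{A\setminus\{y\}}\big[p(y-x)\eta(x)(1-\eta(y))-p(x-y)\eta(y)(1-\eta(x))\big].
\]
Expand the bracket and use that $p_a$ is odd. The matrix of $L$ is then $\mathsf S+\mathsf A$, where $\mathsf S$ is the symmetric generator that performs each move at rate $p_s(z)$. The matrix $\mathsf A$ is antisymmetric, with non-zero entries
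\begin{align*}
\mathsf A(A^{y,z},A)&=-(1-2\rho)\,p_a(z),\\
\mathsf A(A\cup\{x\},A)=-\mathsf A(A,A\cup\{x\})&=2\sqrt\chi\sum_{y\in A}p_a(x-y),\qquad x\notin A.
\end{align*}
The empty set is not coupled to any other set, and we discard it. Define
\[
\psi(A)=\log\sum_{x\in A}e^{-x_1},\qquad\pi_A(x)=e^{-x_1-\psi(A)},\qquad q(A)=\sum_{x\in A}\pi_A(x)(1-\pi_A(x)).
\]
Thus $-\psi$ is a smoothed minimum of $x_1$ over $A$, and $q$ is small when one point of $A$ is far ahead of the rest. Put $\Delta=\psi(B)-\psi(A)$. We claim that every finitely supported $f$ with $\sum_Af(A)^2=1$ satisfies
\begin{equation}\label{form}
\sum_{A,B}f(A)f(B)\big[\mathsf S(B,A)\cosh(\theta\Delta)+\mathsf A(B,A)\sinh(\theta\Delta)\big]\le\theta\,c(\rho)\cdot e+C\theta^{4/3}.
\end{equation}
Let $\cD=\frac12\sum_A\sum_{\rm moves}p_s(z)[f(A^{y,z})-f(A)]^2$ and $\bar q=\sum_Af(A)^2q(A)$.

\emph{One point dominates.} For a move $(y,z)$, write $\pi=\pi_A(y)$. Then $\Delta=\log(1+\pi(e^{-z_1}-1))$. This is concave in $\pi$, and equals $0$ at $\pi=0$ and $-z_1$ at $\pi=1$. Bounding its second derivative, we get
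\begin{equation}\label{delta}
\gamma z_1^2\,\pi(1-\pi)\le\Delta+\pi z_1\le C\pi(1-\pi),\qquad|\Delta|\le C\pi.
\end{equation}
Call $(y,z)$ \emph{blocked} if $y,y+z\in A$ and $p_s(z)>0$. Since $p_s$ is even,
\begin{align*}
-\sum_{\rm moves}p_s(z)z_1\pi_A(y)&=\sum_{\rm blocked}p_s(z)z_1\pi_A(y)\\
&=\tfrac12\sum_{\rm blocked}p_s(z)z_1(1-e^{-z_1})\pi_A(y)\ge\gamma\sum_{\rm blocked}p_s(z)z_1^2\pi_A(y).
\end{align*}
Together with \eqref{delta} this gives $\mathsf S\psi\ge\gamma q$. Summation by parts and Cauchy--Schwarz give $\sum_Af(A)^2\,\mathsf S\psi(A)\le C\cD^{1/2}$. Hence
\begin{equation}\label{hardy}
\bar q\le C\cD^{1/2}.
\end{equation}
We also note that, if $x\in A$ has another point of $A$ within the range of $p$, then $1-\pi_A(x)\ge\gamma$. So the sum of $\pi_A(x)$ over such $x$ is at most $Cq(A)$.

\emph{Proof of \eqref{form}.} By \eqref{delta}, the terms with $\mathsf S$ contribute at most $-\cD+C\theta^2$.

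In the terms of $\mathsf A$ that come from moves, replace $f(B)$ by $f(A)$ and $\sinh(\theta\Delta)$ by $\theta\Delta$. Since $|p_a|\le p_s$, this costs at most $C\theta\cD^{1/2}+C\theta^3$. By \eqref{delta} and the remark after \eqref{hardy},
\[
-\sum_{\rm moves}p_a(z)\Delta=\sum_zp(z)z_1+O(q(A)).
\]
So these terms contribute at most $\theta\,c(\rho)\cdot e+C\theta\cD^{1/2}+C\theta^3$.

In the remaining terms, up to symmetry, $B=A\cup\{x\}$ with $x$ within range of some $y\in A$. Here $0\le\Delta\le C\pi_A(y)$ and $\Delta\le C\pi_B(x)$. Thus $|\mathsf A(B,A)|\Delta$ sums to at most $C$ for fixed $A$, and to at most $Cq(B)$ for fixed $B$. By Cauchy--Schwarz and \eqref{hardy}, these terms contribute at most $C\theta\bar q^{1/2}\le C\theta\cD^{1/4}$.

Finally, $-\cD+C\theta(\cD^{1/2}+\cD^{1/4})\le C\theta^{4/3}$, which proves \eqref{form}.

\emph{Conclusion.} Let $L_n$ be the compression of $L$ to the span of the $\varphi_A$ with $A\subset[-n,n]^d$. Let $F_t$ be the coefficient vector of $e^{tL_n}\varphi_{\{0\}}$. The left-hand side of \eqref{form} is the quadratic form of $e^{\theta\psi}Le^{-\theta\psi}$. Therefore
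\[
\|e^{\theta\psi}F_t\|_2\le\exp\big(t[\theta\,c(\rho)\cdot e+C\theta^{4/3}]\big).
\]
Cylinder functions are a core for $L$ in $L^2(\nu_\rho)$ \cite{Li}, and each $L_n$ is dissipative. By the Trotter--Kato theorem, $F_t(\{-y\})$ converges as $n\to\infty$ to
\[
\chi^{-1}\mathrm{Cov}\big(\xi_0(-y),\xi_t(0)\big)=\P^\rho(Q^{-y}_t=0)=\P^\rho(Q_t=y).
\]
Since $\psi(\{-y\})=y\cdot e$, we obtain \eqref{daviesbd}.
\end{proof}

\subsection{Exclusion processes}

We prove the second assertion of Theorem~\ref{LLN}. Let $u>c(\rho)\cdot e$. Sum \eqref{daviesbd}, with $\theta$ small, over $\|y\|\le C(t+r)$, and use the bounded jump rate of $Q$ for larger $y$. This gives
\begin{equation}\label{tail}
\P^\rho(Q_t\cdot e\ge ut+r)\le Ce^{-\gamma(t+r)},\qquad t,r\ge0.
\end{equation}

Resample $\xi_0$ on $\{x\cdot e<0\}$ and keep the clocks. If we do this one site at a time, then every intermediate configuration has law $\nu_\rho$. So the probability that the process changes somewhere in $\cC$ is at most
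\[
\sum_{x\cdot e<0}\P^\rho(Q^x\text{ visits }\cC).
\]
After a visit, $Q^x$ stays put for one unit of time with probability bounded below. Moreover, $\sum_{x\cdot e<0}\P^\rho(Q_t^x=y)=\P^\rho(Q_t\cdot e>y\cdot e)$. By \eqref{tail}, the sum is at most
\[
C\int_0^\infty(t+g)^d\,\P^\rho(Q_t\cdot e\ge ut+g-|u|)\,dt\le Ce^{-\gamma g}.
\]
Thus, for $B$ determined in $\cC$, the variable $\P^\rho(B\mid\xi_0)$ is within $Ce^{-\gamma g}$ in $L^1$ of a $[0,1]$-valued function of $\xi_0$ on $\{x\cdot e\ge0\}$.

The time reversal of $\xi$ is the exclusion process with rates $p(-z)$ and characteristic velocity $-c(\rho)$. Apply the same argument to it in the direction $-e$. For $A$ determined in $-\cC$, the variable $\P^\rho(A\mid\xi_0)$ is then equally close to a function of $\xi_0$ on $\{x\cdot e<0\}$. Given $\xi_0$, the events $A$ and $B$ are independent, and $\nu_\rho$ is a product measure. Hence their covariance is at most $Ce^{-\gamma g}$ in absolute value.

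\section{The walk at low density}\label{appB}

We prove Lemma~\ref{low}. The first step concerns finitely many particles: for every $J\in\mathbb N$,
\begin{equation}\label{finite}
\lim_{s\to\infty}\ \sup_{|\eta|\le J}\ \frac1s\,\E_\eta\int_0^s\xi_t(X_t)\,dt=0,
\end{equation}
where $|\eta|$ is the number of particles and $\E_\eta$ refers to the start $\xi_0=\eta$.

The environment seen from the walk is a Feller process on the compact set $\{|\eta|\le J\}$, and it conserves $|\eta|$. If \eqref{finite} failed, then a limit of time averages would give an invariant probability measure carried by $\{|\eta|=j\}$ for some $j\ge1$.

For $j\ge2$, the gaps between the particles would then have an invariant probability measure. This is impossible, because the gaps form an irreducible chain for which the infinite counting measure is invariant. For $j=1$, the position of the particle relative to the walk is an irreducible birth-and-death chain. Away from the origin it is a homogeneous random walk with drift $\alpha-\beta-\kappa>0$, so it is transient. This proves \eqref{finite}.

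Next, fix $\lambda\in(\kappa,\alpha-\beta)$. The process
\[
X_t+(\alpha-\beta)t-2(\alpha-\beta)\int_0^t\xi_s(X_s)\,ds
\]
is a martingale with bounded jumps and bounded jump rate. Apply \eqref{finite} on consecutive time intervals of a large fixed length, and use the Markov property and Azuma's inequality. We obtain, for a suitable $K$ and uniformly in $|\eta|\le11$,
\begin{equation}\label{fast}
\P_\eta\Big(X_w\le-\lambda w,\ \sup_{t\le w}|X_t|\le Kw\Big)\ge1-Ce^{-\gamma w}.
\end{equation}

Let $\rho$ be small, and put
\[
\epsilon=\rho,\qquad T=\rho^{-6},\qquad n=\lceil\rho^{-11/2}\rceil,\qquad w=T/n\sim\rho^{-1/2}.
\]
For large $K'$, the particles that start outside $[-K'w,K'w]$ do not affect the event in \eqref{fast}, except with probability $Ce^{-\gamma w}$. At density $2\rho$, this interval contains more than $11$ particles with probability $O(w^{-12})$.

Since $c(\rho)-3b\to-\kappa>-\lambda$ as $\rho\downarrow0$, the event in \eqref{fast} implies \eqref{short}. By \eqref{chain},
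\[
\P^{2\rho}(\cB(T,3b)^c)=O(nw^{-12})=O(w^{-1}).
\]
By \eqref{max2}, condition \eqref{hypH} holds with $H=CT^{8/5}$, and $H/(bT)^2=O(\rho^{2/5})$. For all small $\rho$, Proposition~\ref{crit} therefore applies and gives $v(\rho)<c(\rho)$.

\end{document}
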